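\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem*{them}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\CP{{\mathbb C\mathbb P}}
\def\RP{{\mathbb R\mathbb P}}
\def\WW{{\mathscr W}}
\def\Rm{{\mathcal R}}
\begin{document}

\title{Weyl Curvature, Hyperbolic Cusps, and Cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gursky and LeBrun proved that a positive K\"ahler-Einstein metric on a compact $4$-manifold minimizes the Weyl functional among conformal classes of positive Yamabe constant, and among those of symplectic type. We determine the infimum over {\em all} conformal classes, on every smooth compact $4$-manifold $M$. It equals $12\pi^2|\tau(M)|$ if $M$ is oriented, and $0$ if $M$ is non-orientable. In particular, the product metric on $S^2\times S^2$ is not an absolute minimizer, and LeBrun's conjecture that positive Hermitian Einstein metrics are absolute minimizers fails on every del Pezzo surface except $\CP_2$.
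\end{abstract}

Let $(M,g)$ be a smooth compact connected Riemannian $4$-manifold without boundary. Its curvature tensor $\Rm$ is assembled from the scalar curvature $s$, the trace-free Ricci curvature $\mathring r$, and the Weyl curvature $W$. The last of these vanishes exactly when $g$ is locally conformally flat, and the {\em Weyl functional}
$$\WW([g])=\int_M|W|^2\,d\mu$$
depends only on the conformal class $[g]$. Here $W$ and $\Rm$ are normed as endomorphisms of $\Lambda^2$. The subject of this article is the diffeomorphism invariant
$$w(M)=\inf_{[g]}\WW([g]),$$
whose systematic study was begun by O.~Kobayashi \cite{kob}.

When $M$ is oriented, the Weyl curvature splits as $W=W_++W_-$, and the signature of $M$ is given by
\begin{equation}\label{sig}
12\pi^2\tau(M)=\int_M\left(|W_+|^2-|W_-|^2\right)d\mu .
\end{equation}
As Atiyah, Hitchin, and Singer \cite{ahs} noticed, it follows that
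\begin{equation}\label{lower}
\WW([g])\geq12\pi^2|\tau(M)|,
\end{equation}
with equality iff $W_+\equiv0$ or $W_-\equiv0$. The Fubini-Study metric on $\CP_2$ is thus a minimizer. On the other hand, \eqref{lower} says nothing about $S^2\times S^2$, where the standard product metric has $\WW=64\pi^2/3$. Kobayashi \cite{kob} found evidence that this metric is nonetheless a minimizer, and two later theorems pointed in the same direction. The first \cite{gursky} involves the Yamabe constant $Y([g])$.

\begin{them}[Gursky]
If $M$ is oriented, $b_+(M)>0$, and $Y([g])>0$, then
\begin{equation}\label{gl}
\int_M|W_+|^2d\mu\geq\frac{4\pi^2}{3}(2\chi+3\tau)(M).
\end{equation}
\end{them}

The second \cite{leb} concerns the del Pezzo surfaces, whose underlying oriented manifolds are $S^2\times S^2$ and $\CP_2\#k\overline{\CP}_2$, $0\leq k\leq8$. These have $b_+=1$, so a conformal class determines a non-trivial self-dual harmonic $2$-form $\omega$ up to scale. The class is of {\em symplectic type} if $\omega$ has no zeros.

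\begin{them}[LeBrun]
On a del Pezzo surface, every conformal class of symplectic type satisfies
$$\int_M|W_+|^2d\mu\geq\frac{4\pi^2}{3}\frac{(c_1\cdot[\omega])^2}{[\omega]^2}\geq\frac{4\pi^2}{3}(2\chi+3\tau)(M).$$
\end{them}

Positive K\"ahler-Einstein metrics achieve equality in both theorems. This, together with a toric result for the two del Pezzo surfaces that carry no such metric, led LeBrun \cite[\S5]{leb} to conjecture that a Hermitian Einstein metric with positive Einstein constant always minimizes $\WW$ among all conformal classes. He later showed \cite{balance} that \eqref{gl} can fail on connected sums of sufficiently many copies of $S^2\times S^2$, but those examples do not bear on the del Pezzo case. Recent work includes the strict energy inequalities for connected sums of Malchiodi and Malizia \cite{mm1,mm2}, and Lai's gap theorems \cite{lai} for classes of positive Yamabe constant.

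Our main result is that, once all restrictions on the conformal class are dropped, \eqref{lower} is the only lower bound there is.

\begin{main}\label{A}
Let $M$ be any smooth compact connected $4$-manifold without boundary. If $M$ is oriented, then
$$\inf_{[g]}\int_M|W|^2d\mu=12\pi^2|\tau(M)|,\qquad
\inf_{[g]}\int_M|W_+|^2d\mu=12\pi^2\max\{\tau(M),0\}.$$
If $M$ is non-orientable, then $\inf_{[g]}\int_M|W|^2d\mu=0$.
\end{main}

The proof is completed in \S\ref{cob}. It follows that the absolute minimizers on oriented $4$-manifolds are precisely the self-dual and anti-self-dual conformal classes. In particular, the conjectures just mentioned are false.

\begin{main}\label{B}
Let $M$ be the underlying oriented $4$-manifold of a del Pezzo surface other than $\CP_2$. Then
$$\inf_{[g]}\int_M|W_+|^2d\mu=0,$$
and no Einstein metric of positive scalar curvature on $M$ minimizes $\WW$. If $M$ is $S^2\times S^2$ or $\CP_2\#\overline{\CP}_2$, then $w(M)=0$, and $\WW$ has no minimizer at all.
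\end{main}

Thus neither Gursky's hypothesis nor LeBrun's can be removed, even if the right-hand side of \eqref{gl} is replaced by an arbitrarily small positive number. Theorem \ref{A} also has a pointwise form, which is deduced, along with Theorem \ref{B}, in \S\ref{delp}.

\begin{main}\label{C}
Let $M$ be a smooth compact connected oriented $4$-manifold without boundary, and let $2\leq p\leq\infty$. As $g$ ranges over the unit-volume metrics on $M$,
$$\inf\|W\|_{L^p}=2\pi\sqrt{3|\tau(M)|},\qquad\inf\|W_+\|_{L^p}=2\pi\sqrt{3\max\{\tau(M),0\}}.$$
In particular, $M$ has unit-volume metrics with uniformly arbitrarily small Weyl curvature iff $\tau(M)=0$.
\end{main}

We prove Theorem \ref{A} by showing that $w$ is unchanged by surgery. In \S\ref{cusps} we see that a cusp can be Dehn filled, along any slope, at an arbitrarily small cost in $\int|\Rm|^2d\mu$. In \S\ref{surg} this is used to construct metrics of small Weyl energy on the pieces $D^2\times S^2$ and $D^3\times S^1$ that are inserted in a surgery. Two results from hyperbolic geometry are essential here: Ivan\v si\'c's hyperbolic link of tori in $S^4$ \cite{iv1,iv2}, and the hyperbolic knot complements containing large balls found by Purcell and Souto \cite{ps}.

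Several of the ideas have precedents. The passage from surgery to cobordism is modeled on Gromov and Lawson \cite{gl}, and the shrinking of tori on Cheeger and Gromov \cite{cg}. Dehn filling of higher-dimensional hyperbolic cusps was used by Anderson \cite{and} and Bamler \cite{bam} to construct Einstein metrics, although for that purpose the slopes must be long. The conformal flatness of $\HH^3\times S^1$ underlies the constructions of Braam \cite{braam} and LeBrun \cite{explicit}, and Taubes \cite{taubes} has used hyperbolic knot complements to produce metrics of small self-dual Weyl curvature on certain $4$-manifolds.

\section{Cusps and Dehn Filling}\label{cusps}

Let $T^k=\RR^k/\ZZ^k$, and call a metric on $T^k$ {\em invariant} if it is preserved by translations. By the {\em energy} of a region in a Riemannian $4$-manifold we will mean the integral $\int|\Rm|^2d\mu$ over that region. It is unchanged by constant rescalings of the metric, and it dominates $\int|W|^2d\mu$.

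\begin{lem}\label{scale}
Let $(B,g_B)$ be a compact Riemannian $(4-k)$-manifold, possibly with boundary, and let $h_b$, $b\in B$, be a smooth family of invariant metrics on $T^k$. For $\delta>0$, the energy of the metric $g_\delta=g_B+\delta^2h_b$ on $B\times T^k$ is $\delta^k$ times that of $g_1$.
\end{lem}
\begin{proof}
After lifting to $B\times\RR^k$, the map $(b,x)\mapsto(b,\delta x)$ is an isometry from $g_\delta$ to $g_1$. Since $|\Rm|$ depends only on $b$, it is therefore the same function for both metrics. Their volume measures differ by the factor $\delta^k$.
\end{proof}

By a {\em cusp} we will mean an end of a Riemannian $4$-manifold which is isometric to $[0,\infty)\times T^k\times T^{3-k}$, $k\in\{2,3\}$, with a metric
$$dt^2+e^{-2t}h'+h'',$$
where $h'$ and $h''$ are invariant metrics on the two tori. The case $k=3$ is that of a hyperbolic cusp with cross-section $T^3$. The case $k=2$ is the product of a circle with a cusp of an orientable hyperbolic $3$-manifold.

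To {\em Dehn fill} a cusp, one truncates it at some value of $t$ and attaches $T^2\times D^2$ by a diffeomorphism of the boundary. Every diffeomorphism of $T^3$ is isotopic to a linear one \cite{wald}. We may therefore always choose linear coordinates $(x_1,x_2,x_3)$ on the cross-section $T^3=T^2\times S^1$ so that the $x_3$-circles are the boundaries of the attached disks.

\begin{prop}\label{fill}
Let $(X,g)$ be a Riemannian $4$-manifold which is the union of a compact set and finitely many disjoint cusps, and let $\hat X$ be obtained by Dehn filling all the cusps in any manner. Let $K\subset X$ be compact, and let $a,\varepsilon>0$. Then one can truncate the cusps so as to leave a compact region $X_0\supset K$, and extend $g|_{X_0}$ to a smooth metric on $\hat X$, in such a way that
\begin{enumerate}
\item[(i)] the attached copies of $T^2\times D^2$ have total energy less than $\varepsilon$; and
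\item[(ii)] each of them contains a region $[-a,a]\times T^2\times S^1$, given by the product of $T^2$ with a concentric annulus in $D^2$, on which the metric is
$$dt^2+9a^2(dx_1^2+dx_2^2)+dx_3^2 .$$
\end{enumerate}
\end{prop}
\begin{proof}
We treat each cusp separately. Call a metric {\em cylindrical} if it has the form $dt^2+h$ for a fixed invariant metric $h$ on $T^3$. Three building blocks are needed.

First, the cusp can be made cylindrical. Fix a smooth positive function $f$ on $[0,1]$ which equals $e^{-u}$ near $u=0$ and is constant near $u=1$. Keep the given metric for $t\leq t_0$, and continue it over $[t_0,t_0+1]\times T^3$ by
$$dt^2+e^{-2t_0}f(t-t_0)^2h'+h''.$$
This is cylindrical near $t=t_0+1$. By Lemma \ref{scale}, with $B=[0,1]\times T^{3-k}$, the new piece has energy $Ce^{-kt_0}$, where $C$ is independent of $t_0$.

Second, any two cylindrical metrics can be joined. Given invariant metrics $h_0$ and $h_1$ on $T^3$, connect them by a smooth path $h_u$, $u\in[0,1]$, of invariant metrics which is constant near both ends. On the neck $[0,L]\times T^3$, with $t=Lu$, consider
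$$dt^2+h_{t/L}=L^2\left(du^2+L^{-2}h_u\right).$$
By Lemma \ref{scale} and scale invariance, its energy is $C'L^{-3}$, where $C'$ is independent of $L$.

Third, a suitable cylindrical metric can be capped off. Fix a rotationally symmetric metric $g_D$ on $D^2$ which equals $dt^2+dx_3^2$ near the boundary. The metric
$$\eta^2(dx_1^2+dx_2^2)+g_D$$
on $T^2\times D^2$ is cylindrical near the boundary, and by Lemma \ref{scale} it has energy $C''\eta^2$.

Now choose $t_0$ so large that $K$ lies in the truncated region and the first piece has as little energy as we like. Choose $\eta$ so small that the same holds for the cap. Join the first piece to the flat region described in (ii) by one neck, and join that region to the cap by another. When both necks are long enough, their energies are also as small as we like. The pieces added beyond $t=t_0$ form a copy of $T^2\times D^2$, attached in the prescribed way.
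\end{proof}

We will apply this to the following example.

\begin{them}[Ivan\v si\'c \cite{iv1,iv2}]
There is a complete hyperbolic $4$-manifold of volume $8\pi^2/3$, with five cusps, each of cross-section $T^3$, which has a Dehn filling diffeomorphic to the standard $S^4$.
\end{them}

Martelli \cite[\S1]{mart} has since given another proof of this, and has described the resulting link explicitly.

View $S^4$ as the unit sphere in $\CC\times\RR^3$, with coordinates $(z,y)$. The regions $|y|\leq|z|$ and $|y|\geq|z|$ give the usual decomposition
$$S^4=(S^1\times D^3)\cup(D^2\times S^2).$$
We call an embedding of $S^1\times D^3$ in $S^4$ {\em standard} if some diffeomorphism of $S^4$ carries it to the inclusion of the first piece. The closure of its complement is then $D^2\times S^2$, and the two product structures on the common boundary $S^1\times S^2$ agree.

\begin{prop}\label{sphere}
For any $a,\varepsilon>0$, there is a metric $g$ on $S^4$ with $\WW([g])<\varepsilon$ and a standard embedding of
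$$\{(x,y)\in(\RR/\ZZ)\times\RR^3~:~|y|\leq a\}$$
which pulls $g$ back to the flat metric $dx^2+|dy|^2$.
\end{prop}
\begin{proof}
Apply Proposition \ref{fill} to Ivan\v si\'c's manifold. Since $W=0$ on the hyperbolic part, the resulting metric on $S^4$ has $\WW<\varepsilon$. In one of the flat regions given by (ii), the factor $T^2$ is a square torus of side $3a$. Hence there is an open square $U\subset T^2$ such that $[-a,a]\times U$ contains a closed Euclidean $3$-ball $B$ of radius $a$. The tube $S^1\times B$, with $x=x_3$, has the required metric.

It remains to check that this tube is standard. Identify $U$ with $\RR^2$, and identify the interior of $D^2$ equivariantly with $\CC$. This gives a chart $\RR^2\times\CC\hookrightarrow S^4$ in which the tube is swept out by rotating an embedded $3$-ball in the half-space $\RR^2\times\RR^+$ around the plane $\RR^2\times\{0\}$. The model tube $|y|\leq|z|$ has the same description in stereographic coordinates based at a point with $z=0$. By the disk theorem \cite{palais}, we may assume, after a diffeomorphism of $S^4$, that the two charts agree on a large ball containing both tubes. By the disk theorem again, the two embedded $3$-balls differ by a compactly supported diffeomorphism of the half-space, composed perhaps with a reflection of $\RR^2$. Extending this map by rotation gives a diffeomorphism of $S^4$ which carries one parametrized tube to the other.
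\end{proof}

\begin{rmk}
Saratchandran \cite{sar} has found a hyperbolic link of tori in $S^2\times S^2$ by Dehn filling. Proposition \ref{fill}, applied to his example, already gives $w(S^2\times S^2)=0$. We will not need this.
\end{rmk}

\section{Circles and Spheres}\label{surg}

In this section, $M$ is a compact connected $4$-manifold without boundary, orientable or not. We will repeatedly glue Riemannian manifolds along overlapping regions by conformal diffeomorphisms. The result then carries a smooth conformal class, whose Weyl energy is at most the sum of the Weyl energies of the pieces.

To prepare for this, we must put the metric in a normal form near a submanifold. The standard logarithmic cut-off does this even in codimension two.

\begin{lem}\label{cut}
Let $g$ be a metric on $M$, and let $S\subset M$ be a compact submanifold of codimension $q\geq2$. Let $g_0$ be a smooth metric, defined near $S$, which agrees with $g$ on $TM|_S$. Then, for any $\varepsilon>0$, there is a metric $g'$ on $M$ which equals $g_0$ near $S$ and satisfies $\WW([g'])<\WW([g])+\varepsilon$.
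\end{lem}
\begin{proof}
Let $\rho$ be the distance from $S$. Distances, derivatives and norms are taken with respect to $g$, and $C$ will denote constants independent of the small parameter $\delta>0$. Near $S$ we have $|\nabla\rho|=1$ and $|\nabla^2\rho|\leq C/\rho$, while the tensor $\gamma=g_0-g$ satisfies
$$|\gamma|\leq C\rho,\qquad|\nabla\gamma|+|\nabla^2\gamma|\leq C.$$
Fix a smooth $\psi:\RR\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and set
$$\phi=\psi\left(\frac{\log\rho}{\log\delta}\right),\qquad g'=g+\phi\gamma .$$
Then $g'=g_0$ for $\rho\leq\delta^2$, and $g'=g$ for $\rho\geq\delta$. In between,
$$|\nabla\phi|\leq\frac{C}{\rho|\log\delta|},\qquad|\nabla^2\phi|\leq\frac{C}{\rho^2|\log\delta|},$$
and hence
$$|\phi\gamma|\leq C\delta,\qquad|\nabla(\phi\gamma)|\leq C,\qquad|\nabla^2(\phi\gamma)|\leq C+\frac{C}{\rho|\log\delta|}.$$
For small $\delta$, the metric $g'$ is thus uniformly equivalent to $g$. Its curvature is bounded by $C+C/(\rho|\log\delta|)$ for $\delta^2\leq\rho\leq\delta$, and by $C$ for $\rho\leq\delta^2$. The energy of $g'$ on $\{\rho\leq\delta\}$ is therefore at most
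$$C\delta^q+\frac{C}{|\log\delta|^2}\int_{\delta^2}^{\delta}\rho^{q-3}\,d\rho\leq C\delta^2+\frac{C}{|\log\delta|},$$
which tends to zero with $\delta$.
\end{proof}

When $S$ is a point, we recover an inequality of Kobayashi \cite{kob}.

\begin{lem}\label{sum}
Any connected sum satisfies $w(M_1\#M_2)\leq w(M_1)+w(M_2)$.
\end{lem}
\begin{proof}
By Lemma \ref{cut}, any metrics on $M_1$ and $M_2$ can be made flat near a point at an arbitrarily small cost. After rescaling, each then contains a Euclidean ball of radius $2$. Delete the concentric open balls of radius $1/2$, and identify the remaining annuli by inversion in the unit sphere, composed with a reflection if the orientations call for it.
\end{proof}

Recall that {\em surgery} on a framed $k$-sphere in $M$ replaces a tubular neighborhood $S^k\times D^{4-k}$ with $D^{k+1}\times S^{3-k}$. The result depends only on the isotopy class of the framed embedding. Given a metric, we may therefore take the normal framing to be orthonormal, and use the normal exponential map to define the product coordinates. We refer to these as Fermi coordinates.

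\begin{prop}\label{circle}
If $M'$ is obtained from $M$ by surgery on a framed circle, then $w(M')\leq w(M)$.
\end{prop}
\begin{proof}
Fix a metric $g$ on $M$ and a number $\varepsilon>0$. Let $\ell$ be the length of the circle, and take Fermi coordinates $(x,y)\in(\RR/\ell\ZZ)\times\RR^3$, where $x$ is arc-length. Along the circle, $g$ agrees with $dx^2+|dy|^2$. By Lemma \ref{cut}, at a cost of less than $\varepsilon$, we can make these two metrics coincide for $|y|\leq r$, for some $r>0$. Choose an integer $N\geq\max\{2,\ell/r\}$, and multiply all lengths by $2N/\ell$. The metric is now $dx^2+|dy|^2$ on the tube
$$x\in\RR/2N\ZZ,\qquad|y|\leq2 .$$
Setting $v=|y|$, we have
\begin{equation}\label{h2}
\frac{dx^2+|dy|^2}{v^2}=\frac{dx^2+dv^2}{v^2}+g_{S^2},
\end{equation}
where $g_{S^2}$ is the unit round metric. The right-hand side is the product metric on $\HH^2\times S^2$, which is thus conformally flat.

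In the upper half-plane $\{(x,v):v>0\}$, consider the ideal polygon with vertices $0,1,\ldots,N,\infty$. Its double $\Sigma$ is a complete hyperbolic surface, diffeomorphic to a sphere with $N+2$ punctures. The sides joining consecutive integers are semicircles of radius $1/2$, so the part of the polygon with $v\geq1$ is the strip $[0,N]\times[1,\infty)$. The end of $\Sigma$ at $\infty$ therefore has an embedded neighborhood
$$E=(\RR/2N\ZZ)\times[1,\infty)$$
with metric $(dx^2+dv^2)/v^2$. Let $\Sigma_0$ be the result of deleting the part of $E$ where $v>2$. This is a closed disk with $N+1$ punctures. By \eqref{h2}, we can glue $M-\{|y|<1\}$ conformally to $\Sigma_0\times S^2$ along the common region $1\leq v\leq2$.

We now close up the $N+1$ remaining ends. For large $a$, the punctures of $\Sigma_0$ have neighborhoods, disjoint from each other and from $E$, which are isometric to $(\RR/\ZZ)\times[a,\infty)$ with the metric $(dx^2+dv^2)/v^2$. By \eqref{h2} again, each corresponding end of $\Sigma_0\times S^2$ is conformal to the region $|y|\geq a$ in the flat manifold $(\RR/\ZZ)\times\RR^3$. Proposition \ref{sphere} provides a metric on $S^4$ with $\WW<\varepsilon/(N+1)$ which contains a standard flat tube $|y|\leq2a$. Delete $\{|y|>2a\}$ from the end, delete $\{|y|<a\}$ from a copy of this $S^4$, and glue along $a\leq|y|\leq2a$.

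Because the tube is standard, each such step attaches $D^2\times S^2$ compatibly with the product structure. In other words, it fills in one puncture of $\Sigma_0$. After all $N+1$ steps, $\Sigma_0\times S^2$ has become $D^2\times S^2$, attached to the exterior of the original circle by means of the given framing. So the manifold we have built is $M'$. Since $\Sigma_0\times S^2$ is conformally flat, the resulting conformal class has Weyl energy less than $\WW([g])+2\varepsilon$.
\end{proof}

For surgery in codimension two, we need a second fact from hyperbolic geometry.

\begin{them}[Purcell-Souto \cite{ps}]
For every $R>0$, there is a knot in $S^3$ whose complement has a complete finite-volume hyperbolic metric containing an embedded hyperbolic ball of radius $R$.
\end{them}

\begin{prop}\label{twosphere}
If $M'$ is obtained from $M$ by surgery on a framed $2$-sphere $S$, then $w(M')\leq w(M)$.
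\end{prop}
\begin{proof}
Fix a metric $g$ on $M$ and a number $\varepsilon>0$. Every diffeomorphism of $S^2$ extends over $D^3$ \cite{smale}, so reparametrizing $S$ does not change $M'$. By uniformization and a conformal change of $g$, we may thus assume that the induced metric on $S$ is $g_{S^2}$. Take Fermi coordinates $S^2\times D^2$, with polar coordinates $(\rho,\theta)$ on the disk, and let
$$g_0=\cos^2\!\rho\;g_{S^2}+d\rho^2+\sin^2\!\rho\;d\theta^2 .$$
This is the metric of the round $4$-sphere near a totally geodesic $2$-sphere. It is smooth, and it agrees with $g$ on $TM|_S$. By Lemma \ref{cut}, at a cost of less than $\varepsilon$, we can make the metric equal to $g_0$ for $\rho\leq r$, for some $r\in(0,\pi/2)$.

Define $t$ by $\sinh t=\cot\rho$. Then $dt=-d\rho/\sin\rho$, so
\begin{equation}\label{h3}
\frac{g_0}{\sin^2\rho}=dt^2+\sinh^2\!t\;g_{S^2}+d\theta^2 .
\end{equation}
This is the product metric on $\HH^3\times S^1$, written in polar coordinates on $\HH^3$. That metric is thus conformally flat, and the punctured neighborhood $0<\rho\leq r$ of $S$ is conformal to the region $t\geq R$, where $\sinh R=\cot r$.

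Choose a hyperbolic knot complement $Z\subset S^3$ containing an embedded closed ball $B_{R+1}$ of radius $R+1$, and let $t$ also denote the distance from its center. Give $Z\times S^1$ the product metric, where the circle has length $2\pi$. This manifold is conformally flat, and has a single cusp, with $k=2$. Filling in the knot exhibits $S^3\times S^1$ as one of its Dehn fillings. Hence Proposition \ref{fill} yields a metric on $S^3\times S^1$ which has $\WW<\varepsilon$ and is given by \eqref{h3} on $B_{R+1}\times S^1$.

Delete $\{t<R\}$ from $S^3\times S^1$, and delete $S\cup\{t>R+1\}$ from $M$. By \eqref{h3}, what remains can be glued conformally along $R\leq t\leq R+1$. The complement of the open ball $\{t<R\}$ in $S^3$ is a closed $3$-disk, and the gluing respects the product structure of $S^2\times S^1$. We have therefore replaced $S^2\times D^2$ with $D^3\times S^1$, and so obtained $M'$. The resulting conformal class has Weyl energy less than $\WW([g])+2\varepsilon$.
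\end{proof}

In dimension four, a surgery on a circle is undone by a surgery on a $2$-sphere, and vice versa. Propositions \ref{circle} and \ref{twosphere} therefore combine to give:

\begin{thm}\label{inv}
If $M'$ is obtained from $M$ by surgery on a framed circle or a framed $2$-sphere, then $w(M')=w(M)$.
\end{thm}

\section{Cobordism and the Signature}\label{cob}

The following fact is standard, but we include the argument.

\begin{lem}\label{handles}
Let $M_0$ and $M_1$ be compact connected $4$-manifolds without boundary. Suppose either that they are oriented and oriented-cobordant, or that they are both non-orientable and are cobordant in the unoriented sense. Then they are related by a finite sequence of surgeries on framed circles and framed $2$-spheres.
\end{lem}
\begin{proof}
Choose a connected cobordism, oriented in the first case. It has a handle decomposition in which the handles are attached in order of index, and there are none of index $0$ or $5$; see \cite{milnor}. Attaching a $1$-handle changes a connected level manifold by a connected sum with an $S^3$-bundle over $S^1$. In the oriented case this bundle is trivial. In the non-orientable case it can be taken to be trivial, by sliding one foot of the handle around an orientation-reversing loop. So the level above the $1$-handles is $M_0\#m_0(S^1\times S^3)$ for some $m_0\geq0$. Dually, the level below the $4$-handles is $M_1\#m_1(S^1\times S^3)$ for some $m_1\geq0$.

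These two levels are separated by $2$- and $3$-handles, which effect surgeries on circles and $2$-spheres. Finally, each summand $S^1\times S^3$ can be removed by surgery on its circle factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose first that $M$ is oriented. Since $w$ does not depend on the orientation, in computing it we may assume that $\tau=\tau(M)\geq0$. The signature is a complete invariant of oriented cobordism in dimension four \cite{thom}. Thus $M$ is cobordant to the connected sum $\tau\CP_2$, understood to be $S^4$ if $\tau=0$. The round metric shows that $w(S^4)=0$, and the Fubini-Study metric, which has $W_-=0$, shows that $w(\CP_2)=12\pi^2$. Lemma \ref{handles}, Theorem \ref{inv}, and Lemma \ref{sum} now give
$$w(M)=w(\tau\CP_2)\leq12\pi^2\tau .$$
The opposite inequality is \eqref{lower}, so $w(M)=12\pi^2|\tau(M)|$. For either orientation, \eqref{sig} says that
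\begin{equation}\label{half}
\int_M|W_+|^2d\mu=\tfrac12\WW([g])+6\pi^2\tau(M),
\end{equation}
and the infimum of this quantity is $6\pi^2(|\tau|+\tau)=12\pi^2\max\{\tau,0\}$.

Now suppose that $M$ is non-orientable. The unoriented cobordism group is $\ZZ_2\oplus\ZZ_2$, generated by $\RP^4$ and $\RP^2\times\RP^2$ \cite{thom}. The surface $F=\RP^2\#\RP^2\#\RP^2$ is cobordant to $\RP^2$, and carries a hyperbolic metric. Hence $Q=F\times\RP^2$ is cobordant to $\RP^2\times\RP^2$, and by \eqref{h2} it carries a conformally flat metric. So does $\RP^4$. The four cobordism classes are therefore represented by the connected non-orientable manifolds
$$\RP^4,\qquad Q,\qquad\RP^4\#Q,\qquad\RP^4\#\RP^4,$$
all of which have $w=0$ by Lemma \ref{sum}. Lemma \ref{handles} and Theorem \ref{inv} then show that $w(M)=0$.
\end{proof}

\section{Del Pezzo Surfaces and Pointwise Bounds}\label{delp}

\begin{proof}[Proof of Theorem \ref{B}]
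Each manifold in question has $\tau\leq0$, so the infimum of $\int|W_+|^2d\mu$ is zero by Theorem \ref{A}. Each also has $b_+=1$ and $2\chi+3\tau>0$. By Gursky's theorem, a metric of positive scalar curvature on it therefore has $\int|W_+|^2d\mu>0$, and \eqref{half} shows that such a metric cannot minimize $\WW$.

If $M$ is $S^2\times S^2$ or $\CP_2\#\overline{\CP}_2$, then $\tau(M)=0$, so $w(M)=0$, and a minimizer would be conformally flat. But Kuiper \cite{kuiper} proved that the only compact simply connected conformally flat $4$-manifold is $S^4$.
\end{proof}

It is instructive to see where the minimizing sequences lie. On a del Pezzo surface, a conformal class which violates \eqref{gl} cannot have positive Yamabe constant, by Gursky's theorem, and its self-dual harmonic $2$-form must vanish somewhere, by LeBrun's. All but finitely many terms of any minimizing sequence on the manifolds of Theorem \ref{B} thus have both of these properties.

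Theorem \ref{A} also identifies the Einstein metrics which are absolute minimizers on an oriented $4$-manifold: they are those with $W_+\equiv0$ or $W_-\equiv0$. If the Einstein constant is positive, the classification of Hitchin and Friedrich-Kurke \cite[Theorem 13.30]{besse} leaves only the round metric on $S^4$ and the Fubini-Study metric on $\CP_2$, up to scale and orientation.

\begin{proof}[Proof of Theorem \ref{C}]
For a unit-volume metric, $\|W\|_{L^2}\leq\|W\|_{L^p}\leq\|W\|_{L^\infty}$. The lower bound thus follows from \eqref{lower}, and it suffices to prove the upper bound for $p=\infty$. Given any metric $g$ and any $\eta>0$, set
$$f=(|W|_g^2+\eta)^{1/2},\qquad V=\int_Mf^2d\mu_g,\qquad\hat g=V^{-1/2}fg .$$
The smooth metric $\hat g$ has unit volume, and
$$|W|_{\hat g}=V^{1/2}\,\frac{|W|_g}{f}\leq V^{1/2}$$
everywhere. Since $V\to\WW([g])$ as $\eta\to0$, the claim follows from Theorem \ref{A}. The same argument applies with $W_+$ in place of $W$.
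\end{proof}

\section{Remaining Questions}

Theorem \ref{A} computes the infimum, but does not decide when it is attained. On $\CP_2\#k\overline{\CP}_2$, $2\leq k\leq8$, a minimizer would have to be an anti-self-dual conformal class that is not of symplectic type, and our methods do not show whether one exists. Nor do they show whether the Fubini-Study class is the only minimizer on $\CP_2$, which is all that survives of the conjecture in \cite{leb}.

The restricted minimization problems also remain of interest. For the Hermitian Einstein metrics on $\CP_2\#\overline{\CP}_2$ and $\CP_2\#2\overline{\CP}_2$, one may still ask whether $\WW$ is minimized among all classes of symplectic type, or among those of positive Yamabe constant. Partial results can be found in \cite{leb,lai}.

Finally, in dimension $n>4$, Kobayashi \cite{kob} observed that a non-zero Pontryagin number forces $\inf\int|W|^{n/2}d\mu$ to be positive. It is natural to ask whether the converse holds, as we have shown it does for $n=4$. Our proof does not extend as it stands. The analogue of Lemma \ref{cut} needs codimension at least $n/2$, metrics on spheres of dimension three or more need not be conformally flat, and the hyperbolic link complements we have used are special to low dimensions.

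\appendix
\section{Appendix: Yamabe Constants}

The surgeries of \S\ref{surg} give no control of the Yamabe constant
$$Y([g])=\inf_{u>0}\frac{\int_M(6|\nabla u|^2+su^2)\,d\mu}{\left(\int_Mu^4d\mu\right)^{1/2}} .$$
On $S^2\times S^2$, however, one can say exactly how negative it has to become along a minimizing sequence.

\begin{prop}
Any sequence of conformal classes on $S^2\times S^2$ with $\WW([g_j])\to0$ satisfies $\limsup Y([g_j])\leq-16\sqrt3\,\pi$. Moreover, there is such a sequence with $Y([g_j])\to-16\sqrt3\,\pi$.
\end{prop}
\begin{proof}
By Gursky's theorem, $Y([g_j])\leq0$ for large $j$. Apply the Gauss-Bonnet formula
$$32\pi^2=8\pi^2\chi=\int\left(|W|^2+\frac{s^2}{24}-\frac{|\mathring r|^2}{2}\right)d\mu$$
to a Yamabe minimizer \cite{lp} in $[g_j]$, for which $\int s^2d\mu=Y([g_j])^2$. This gives $Y([g_j])^2\geq768\pi^2-24\WW([g_j])$, and the first claim follows.

For the second, take two copies of the metric on $S^4$ built in Proposition \ref{sphere}. Each is hyperbolic on a region of volume at most $8\pi^2/3$, and has energy less than $\varepsilon$ on the complement, which contains a standard flat tube of radius $a$. Fix a smooth positive function $\varphi$ on $[-1,1]$ with $\varphi(t)=|t|$ for $|t|\geq1/2$. By Lemma \ref{scale}, the metric
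$$a^2\left(dt^2+\varphi(t)^2g_{S^2}\right)+dx^2$$
on $[-1,1]\times S^2\times(\RR/\ZZ)$ has energy $C/a$. Near each boundary component, it coincides with the metric of the flat tube near $|y|=a$. We may therefore remove the two tubes and insert this neck. The result is a smooth metric $g$ on the double of $D^2\times S^2$, which is $S^2\times S^2$. Since $s=-12$ on the hyperbolic regions,
$$\WW([g])\leq2\varepsilon+\frac Ca,\qquad\int s^2d\mu\leq2\cdot144\cdot\frac{8\pi^2}{3}+C'\left(\varepsilon+\frac1a\right),$$
with $C$ and $C'$ independent of $a$ and $\varepsilon$. The Cauchy-Schwarz inequality gives $Y([g])\geq-(\int s^2d\mu)^{1/2}$. Letting $\varepsilon\to0$ and $a\to\infty$ thus produces a sequence with $\WW\to0$ and $\liminf Y\geq-\sqrt{768}\,\pi=-16\sqrt3\,\pi$. The first claim now finishes the proof.
\end{proof}

\end{document}
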